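# Closed G₂-structures exist stably on every spin 7-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed spin 7-manifold admits a closed G₂-structure after connected sum with sufficiently many copies of one fixed 2-connected manifold. In particular, there are simply connected closed manifolds that have a closed G₂-structure but no torsion-free one, which settles an open problem. Moreover, every finitely presented group is the fundamental group of a closed manifold with a closed G₂-structure.

## 1. Introduction

A G₂-structure on a 7-manifold is a *positive* 3-form $\varphi$, that is, one that is linearly equivalent at each point to the standard form. One exists exactly when the manifold is spin. It is *closed* if $d\varphi=0$, and *torsion-free* if also $d{*\varphi}=0$. Every known construction of compact manifolds with holonomy G₂ starts from a closed G₂-structure. Which compact manifolds carry one is a basic open question.

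### Previous results

Crowley and Nordström [CN] proved that every closed spin 7-manifold has a *co*closed G₂-structure. Mayther [Ma] proved h-principles for several other classes of closed stable forms. For closed G₂-structures on compact manifolds no general existence theorem was known; see the surveys [FR, FF].

The known examples come from special constructions:

* holonomy G₂ manifolds, beginning with Joyce's [J];
* locally homogeneous spaces, beginning with Fernández's [F], and products (see [FR]);
* resolutions of orbifolds. Fernández, Fino, Kovalev and Muñoz [FFKM] and Martín-Merchán [MM1] obtained examples with $b_1=1$ that admit no torsion-free structure.

Martín-Merchán [MM2] recently found further examples with finite fundamental group, all satisfying the known necessary conditions for holonomy G₂. That paper records that "it remains an open problem whether there exist simply connected manifolds with closed G₂ structures that do not admit torsion-free ones". Donaldson [D1, §3.1] posed the existence question with prescribed boundary values.

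### New results

Let $N$ be the unit sphere bundle of $\Lambda^2_+S^4\oplus\mathbb R\to S^4$, and put
$$Q=(S^3\times S^4)\,\#\,N .$$
This manifold is 2-connected and has $b_3=2$. It has an orientation-reversing diffeomorphism, so connected sum with $Q$ is unambiguous.

**Theorem 1.** *Let $M$ be a closed connected spin 7-manifold. Then $M\#kQ$ admits a closed G₂-structure for all sufficiently large $k$.*

This is the case $S=\emptyset$ of the following relative statement.

**Theorem 2.** *Let $M$ be a compact connected 7-manifold and $S\subsetneq M$ a closed set containing $\partial M$. Let $\varphi$ be a G₂-structure and $\Phi$ a closed 3-form on $M$, with $\Phi=\varphi$ near $S$. For all sufficiently large $k$ there is a closed G₂-structure on $M\#kQ$, the sums being taken at balls in $M\setminus S$, which outside these balls equals $\Phi+d\beta$ for a 2-form $\beta$ vanishing near $S$.*

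**Corollary 3.**

1. *For large $k$, the simply connected manifold $(S^2\times S^5)\#kQ$ has a closed G₂-structure and no torsion-free G₂-structure.*
2. *Every finitely presented group is the fundamental group of closed 7-manifolds, of infinitely many homotopy types, that have a closed G₂-structure and no torsion-free one.*
3. *For any $b_1,b_2\ge0$ and all sufficiently large $b_3$, some closed 7-manifold with these Betti numbers has a closed G₂-structure.*
4. *Every exact definite 3-form on a closed oriented 6-manifold is the boundary value of a closed G₂-structure on a compact 7-manifold.*

Theorem 1 is analogous to Taubes's theorem on anti-self-dual metrics [T], and part 2 of the corollary to Gompf's theorem on symplectic manifolds [Go]. We give no bound on $k$. Our forms are not exact, because each summand $Q$ contains associative 3-spheres. The existence question for $S^7$ itself is not settled here.

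### Method

We work with local splittings like those of Akbulut and Salur [AS], where a 2-plane field splits the tangent bundle as $E\oplus V$, with $E$ associative and $E\cong\Lambda^2_+V$, and one varies the G₂-structure relative to this splitting. In such a splitting the 3-form is
$$\lambda\,\mathrm{vol}_E-\sum e^l\wedge\omega_l ,$$
and it is positive exactly when $\lambda>0$. This description also underlies Donaldson's adiabatic limit [D2].

The new ingredient is a *plug* (§§3–5), built using the SO(4) symmetry of the splitting. At the cost of summands $Q$, plugs repair a closed form whose coefficient $\lambda$ has become negative (§6). Gromov's convex integration produces a closed form that fails to be positive only in this way (§7).

## 2. Linear algebra

Write $\mathbb R^7=\operatorname{Im}\mathbb H\oplus\mathbb H$, with points $(p,x)$. Let $\mathbf i_1,\mathbf i_2,\mathbf i_3$ be the quaternions $i,j,k$, and let $\omega_l(\xi,\xi')=\langle\mathbf i_l\xi,\xi'\rangle$ on $\mathbb H$. Put
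$$\mu=dp_1\wedge dp_2\wedge dp_3,\qquad \varphi_\lambda=\lambda\mu-\sum_l dp_l\wedge\omega_l .$$
The standard positive form is $\varphi_1$. We use the following standard facts (for (L2), see [D1, §2.1]).

**(L1)** The form $\varphi_\lambda$ is positive for $\lambda>0$. For $\lambda<0$ it lies in the other open $GL(7,\mathbb R)$-orbit. Any 3-dimensional subspace of $\Lambda^2(\mathbb R^4)^*$ on which the wedge product is definite is linearly equivalent to the span of the $\omega_l$.

**(L2)** A 3-form $\rho$ on a 6-dimensional space $W$ is *definite* if it is equivalent to $\operatorname{Re}(dz_1dz_2dz_3)$. It then determines a complex structure up to sign. The form $\rho+dt\wedge\omega$ on $\mathbb R\oplus W$ is positive if and only if $\rho$ is definite and $\omega$ tames one of these two complex structures.

**(L3)** There are linear coordinates in which
$$\varphi_1=\operatorname{Re}(dz_1dz_2dz_3)+dt\wedge\tfrac i2\sum dz_l\wedge d\bar z_l,\qquad \mu=dt\wedge\tfrac i2\,dz_1\wedge d\bar z_1 .$$
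The group G₂ is transitive on unit covectors, and the stabiliser SU(3) of $dt$ is transitive on unit $(1,0)$-covectors.

## 3. SO(4)-invariant closed forms

Let $\Xi$ be the manifold of orthonormal pairs $(q,y)$ in $\mathbb H$. Put $n=y\bar q$ and $n'=\bar qy$. Each of the four maps
$$q,\ y:\Xi\to S^3,\qquad n,\ n':\Xi\to S^2$$
is the unit sphere bundle of a Euclidean vector bundle. The vector space fibres are $q^\perp$, $y^\perp$, and, in the last two cases, $\mathbb H\ni q$.

Let $\sigma$ be the pull-back by $n$ of the area form of $S^2$. Complete $(q,y)$ locally to an oriented orthonormal frame $(q,y,f_2,f_3)$, and put $b_j=\langle dq,f_j\rangle$ and $\hat b_j=\langle dy,f_j\rangle$. The forms
$$\theta=\langle y,dq\rangle,\qquad b=b_2\wedge b_3,\qquad \hat b=\hat b_2\wedge\hat b_3,\qquad e=\hat b_2\wedge b_3-\hat b_3\wedge b_2$$
are globally defined and SO(4)-invariant. They satisfy
$$d\theta=\hat b_2\wedge b_2+\hat b_3\wedge b_3,\qquad db=-d\hat b=\theta\wedge e,\qquad b+\hat b=\sigma+d\theta. \tag{1}$$

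To check (1), put $\eta_l=\langle\mathbf i_lq,dq\rangle$, so that $d\eta_1=2\eta_2\wedge\eta_3$ and cyclically. Then $\theta=\sum n_l\eta_l$ and $b=\sum_{\rm cyc}n_1\,\eta_2\wedge\eta_3$. By invariance it suffices to compute where $n=\mathbf i_1$. There, with $f_j=\mathbf i_jq$, we have $b_j=\eta_j$, $\hat b_2=dn_2-\eta_3$ and $\hat b_3=dn_3+\eta_2$, and (1) follows.

If $x=\sqrt w\,q$, then
$$\sum n_l\,\omega_l=wb+\tfrac12dw\wedge\theta,\qquad \sum n_l\,\iota_x\omega_l=w\theta. \tag{2}$$

Given functions $v,m$ on a region in the half-plane $\{(t,u):u>0\}$, define a closed 3-form on the product of that region with $\Xi$:
$$\varphi[v,m]=-d\big(m\,dt\wedge\theta+(u-v)\,b-v\,\hat b\big). \tag{3}$$
By (1), this can also be written
$$\varphi[v,m]=dv\wedge\sigma-d\big(ub+(m\,dt+dv)\wedge\theta\big). \tag{4}$$
Adding a constant to $v$ does not change the form.

**Definition.** The pair $(v,m)$ is a *profile* if
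$$m>0,\qquad m_u>0,\qquad 0<v_u<1,\qquad v_t^2<4m^2v_u(1-v_u). \tag{5}$$

We often give $u$ and $v$ as functions of $(t,m)$, with $m>0$. In those coordinates (5) reads
$$v_m>0,\quad u_m-v_m>0,\quad \Delta^2<4m^2v_m(u_m-v_m),\qquad\text{where }\Delta=u_mv_t-u_tv_m. \tag{6}$$

**The flat profile.** For $\lambda>0$ put $p=mn$, $x=\sqrt w\,q$ and $t=(w-\lambda m^2)/2$, and set
$$u=mw=m(2t+\lambda m^2),\qquad v=\lambda m^3/3. \tag{7}$$
This identifies $\{p\neq0,\ x\ne0\}\subset\mathbb R^7$ with the product of the whole half-plane and $\Xi$. Here $m\,dt+dv=\frac12m\,dw$, so (2) and (4) give $\varphi[v,m]=\varphi_\lambda$. This is a profile, since
$$\frac{\Delta^2}{4m^2v_m(u_m-v_m)}=\frac{\lambda m^2}{w+\lambda m^2}<1. \tag{8}$$
For $t>0$ the ratio (8) is less than $\frac12$.

**Lemma 4.** *If $(v,m)$ is a profile, then $\varphi[v,m]$ is positive.*

*Proof.* Expanding (3) gives
$$\varphi[v,m]=-m_u\,du\wedge dt\wedge\theta+m\,dt\wedge d\theta-d(u-v)\wedge b+dv\wedge\hat b-u\,\theta\wedge e .$$
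The terms after the first have the form $dt\wedge\Omega_1+du\wedge\Omega_2+\theta\wedge\Omega_3$, where the $\Omega_i$ are 2-forms in the four covectors $b_j,\hat b_j$.

We have $(d\theta)^2=e^2=-2\,b\wedge\hat b\ne0$, and all other products of two of $d\theta,e,b,\hat b$ vanish. So the matrix $(\Omega_i\wedge\Omega_j)$ is proportional to that of the quadratic form
$$m^2dt^2+dv\cdot d(u-v)+u^2\theta^2 .$$
Its $(t,u)$ block has diagonal entry $v_u(1-v_u)$ and determinant $m^2v_u(1-v_u)-v_t^2/4$. By (5) it is positive definite.

By (L1), $\varphi[v,m]$ therefore lies in one of the two open orbits. The set of values $(u,m,m_u,v_u,v_t)$ allowed by (5) is connected, and the flat profile gives a positive form. ∎

**Operations on profiles.** The following operations preserve (5).

* *Scaling.* Multiplying $(u,v,m)$ by a positive constant multiplies the form by that constant. Replacing $(t,m)$ by $(t/T+\text{const},\,Tm)$, with $T>0$, leaves the form unchanged.
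* *Reversal* replaces $(v,m)(t,u)$ by $(v,m)(-t,u)$. It pulls the form back by $t\mapsto-t$ together with $(q,y)\mapsto(\bar q,-\bar y)$. The latter map sends $(\theta,b,\hat b)$ to $(-\theta,b,\hat b)$. It exchanges the bundles $n,n'$ and preserves the bundles $q,y$.
* *Swap* replaces $v$ by $u-v$. Swap followed by reversal pulls the form back by $t\mapsto-t$ together with $(q,y)\mapsto(y,q)$. The latter map sends $(\theta,b,\hat b)$ to $(-\theta,-\hat b,-b)$. It exchanges the bundles $q,y$ and preserves the bundles $n,n'$.

Both maps of $\Xi$ are isometries on the sphere fibres, so they extend linearly to the vector bundles.

## 4. Changing the topology

Over an interval of the boundary $\{u=0\}$ we can fill in the zero section of one of the four vector bundles. If the form extends smoothly and positively, we call the interval a *$q$-edge*, *$y$-edge*, *$n$-edge* or *$n'$-edge*, according to the bundle. The radial coordinates are specified in the lemmas below.

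In the flat profile, $\{t<0\}$ is an $n$-edge, corresponding to the associative plane $x=0$. Likewise $\{t>0\}$ is a $q$-edge, corresponding to the coassociative plane $p=0$. They meet at a *corner*, the origin of $\mathbb R^7$. Every corner below is a copy of this one under the operations of §3.

**Lemma 5.** *Let $A(t),B(t)>0$ be smooth. Then*
$$u=m(A+Bm^2),\qquad v=Bm^3/3+\mathrm{const} \tag{9}$$
*is a profile wherever $m^2(AB'/3-A'B)^2<4B(A+2Bm^2)$. It has a $q$-edge at $m=0$, with smooth coordinates $(t,q,p=mn)$.*

*Proof.* We have $\Delta=m^3(AB'/3-A'B)$, so the stated inequality is (6). The expressions $m^2$, $m\theta$, $mb$ and $m^3\sigma$ are smooth in $(q,p)$. Hence (4) is smooth. At $p=0$ it equals
$$B\mu-\sum_{\rm cyc}dp_1\wedge(dt\wedge\eta_1+A\,\eta_2\wedge\eta_3),$$
which is positive. ∎

Now fix a smooth function $a(t)$ with $0\le a'\le2$, such that $a=2t$ near $0$, $a=-1$ for $t\ll0$ and $a=1$ for $t\gg0$. For $t\le0$ put $m_0=\sqrt{-a}$. Define $\gamma=0$ for $t\ge0$, and $\gamma'=-m_0(1-a'/2)$ for $t\le0$. Then $\gamma$ vanishes near $0$ and is smooth.

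**Lemma 6.** *On $\{m>0,\ w:=m^2+a>0\}$, the functions*
$$u=mw,\qquad v=m^3/3+\gamma$$
*define a profile. It has an $n$-edge for $t<0$, with smooth coordinates $(t,n,x=\sqrt w\,q)$, a corner at $t=0$, and a $q$-edge for $t>0$. Along the $n$-edge the boundary value of $v$ has derivative $-m_0$.*

*Proof.* We have $v_m=m^2$ and $u_m-v_m=m^2+w>m^2$. So (6) holds if $|\Delta|\le2m^3$. For $t\ge0$ we have $\Delta=-m^3a'$, which satisfies this. For $t<0$,
$$-\Delta=(1-a'/2)\,m_0(3m^2-m_0^2)+(a'/2)\,2m^3 ,$$
and $0\le m_0(3m^2-m_0^2)\le2m^3$ by the arithmetic–geometric mean inequality.

Near $t=0$ the profile is the flat one, and for $t>0$ Lemma 5 applies. For $t<0$, the function $m=\sqrt{|x|^2-a}$ is smooth, and
$$m\,dt+dv=\tfrac12m\,dw+hw\,dt,\qquad h=\frac{1-a'/2}{m+m_0}.$$
By (2) and (4),
$$\varphi[v,m]=dv\wedge\sigma-d\Big(m\sum n_l\,\omega_l+h\,dt\wedge\sum n_l\,\iota_x\omega_l\Big),$$
which is smooth. At $x=0$ we have $dv=-m_0\,dt$ and $m_0'-2h=-1/m_0$. So there the form is
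$$e^1\wedge e^2\wedge e^3-\sum e^l\wedge\omega_l,\qquad e^l=m_0\,dn_l-n_l\,dt/m_0 .$$
This is positive. ∎

**Lemma 7.** *Let $K,\delta>0$. There is a profile on a strip $\mathbb R\times(0,u_*)$ with the following properties.*

* *Its edges are, in order of increasing $t$, of types $q,\,n',\,y,\,n,\,q$, separated by corners.*
* *For $t$ outside a compact subset of $(1.4,1.6)$ it has the form (9), with constants $A=A_0$ and $B=B_0$.*
* *The boundary value $g(t)$ of $v$ equals $-K$ on the first edge and $0$ on the last, and $-K\le g\le\delta$.*

*Proof.* Put $P=(m^3-1)/3$. For $t\ll0$ the profile of Lemma 6 is $u=m(m^2-1)$, $v=P-t+\text{const}$, with $m>1$. Its image under swap and reversal has edges $y,n$. For $t\gg0$ that image has the same $u$, and $v=u-P-t+\text{const}$.

Place the image on the left and the original on the right, and join them by
$$u=m(m^2-1),\qquad v=P-t+s(t)\,(u-2P),$$
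where $s$ goes from $1$ to $0$ with $|s'|\le\frac14$. Note that $u-2P=(m-1)^2(m+2)/3$.

We check (6) for $1<m\le2$. Both $v_m$ and $u_m-v_m$ lie in $[m^2,2m^2-1]$, and their sum is $3m^2-1$. So their product exceeds $m^4$. Also
$$|\Delta|\le(3m^2-1)\Big(1+\tfrac1{12}(m-1)^2(m+2)\Big)\le3m^2-1+(m-1)^2(2m+1)=2m^3 .$$

Next we check the edge. The term $s(u-2P)$ equals $w^2H$, where $w=m^2-1$ and $H(t,w)$ is smooth. By (4) it contributes
$$d(w^2H)\wedge\sigma-d\big((2H\,dw+w\,dH)\wedge w\theta\big).$$
This is smooth and vanishes at $x=0$, so the $n$-edge persists.

We obtain a profile with edges $y,n,q$. Its boundary value is non-increasing. By lengthening the middle edge, the total drop can be made any sufficiently large number. The swap of such a profile has edges $q,n',y$, and its boundary value rises instead.

Join a profile of the second kind, with rise $D_1$, to one of the first kind, with drop $D_2$. Their $y$-ends agree up to a constant in $v$. Choose $D_1/D_2=(K+\delta)/\delta$ and multiply $(u,v,m)$ by $\delta/D_2$. Finally, rescale and translate $t$, and add a constant to $v$. ∎

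**Lemma 8.** *Replacing a segment of the $q$-edge of $\mathbb R^7$ by the sequence $q,n',y,n,q$ changes $\mathbb R^7$ by connected sum with $Q$, inside any ball whose interior contains the locus over that segment.*

*Proof.* The functions $|p|^2$ and $|x|^2$ in the charts above make the orbit space a surface with corners. A diffeomorphism between such surfaces that preserves edge types multiplies these functions by smooth positive functions. It therefore lifts to a diffeomorphism of the 7-manifolds. So only the sequence of edge types matters.

Rotating $(q,y)$ in its own oriented plane preserves $n$ and $n'$ and acts linearly on their fibres. Rotate by an angle that goes from $0$ to $\pi/2$ over the interior of the $n'$-edge, and back to $0$ over the interior of the $n$-edge. Cut the angle off for $u$ away from $0$. This turns the sequence into $q,n',q,n,q$.

Take a half-disc in the orbit space around the $n$-edge, and identify $\Xi=S^3\times S^2$ by $(q,n)$. Over the bounding arc lies $S^3\times S^3$, the second factor being the suspension of $S^2$. Before the edge is inserted, this is filled by $S^3\times D^4$. Afterwards it is filled by $D^4\times S^3$. So the insertion is surgery on a round sphere $\{p=0,\ |x|=\text{const}\}$ with its standard framing.

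In the same way, inserting the $n'$-edge is surgery on a concentric sphere. Since $n'=\bar qnq$, its framing is twisted by a generator of $\pi_3SO(3)$.

The two spheres are unknotted, and translating one of them in a $p$-direction moves them into disjoint balls. Each surgery is thus a connected sum with the $S^3$-bundle over $S^4$ whose clutching map is the framing. These bundles are $S^3\times S^4$ and $N$. ∎

## 5. The plug

Let $T_\varepsilon=\{|p|\le\varepsilon,\ |x|\le3\}$. Fix a smooth non-increasing function $\varrho$, equal to $1$ on $(-\infty,1.2]$ and to $0$ on $[1.8,\infty)$. Put $\nu(p)=-\varrho'(|p|)/|p|^2\ge0$, so that $\int_{\mathbb R^3}\nu\mu=4\pi$.

**Proposition 9.** *Let $K>0$ and $0<\delta<1$. For all small $\varepsilon$ there is a closed 3-form $\varphi^\sharp$ on $\mathbb R^7\#Q$, the sum being taken in the interior of $T_\varepsilon$, with these properties.*

1. *It is positive on $T_\varepsilon\#Q$.*
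2. *Outside $T_\varepsilon$, the difference $\varphi^\sharp-\varphi_1$ has a primitive that vanishes outside a compact subset of the interior of $T_{2\varepsilon}$.*
3. *Outside $T_\varepsilon$,*
$$\varphi^\sharp=\varphi_1+F\,\nu(p/\varepsilon)\,\mu+O(\varepsilon)$$
*uniformly, where $F$ is a function with $-\delta\le F\le K+1$, and $F=K$ for $|x|\le1$.*

*Proof.* Let $(v^\flat,m^\flat)$ be the flat profile with $\lambda=\varepsilon^6$. In this proof, partial derivatives are taken in the coordinates $(t,u)$. The positive constants $c,C$ may depend on $K$ and $\delta$, but not on $\varepsilon$. Cut-off functions take values in $[0,1]$ and do not depend on $\varepsilon$.

In Steps 1–3 we construct a profile $(v,m)$ on the half-plane, with the edges of Lemma 7 inserted in $1.4<t<1.6$, such that
$$(v,m)=(v^\flat-f(t),\ m^\flat)\qquad\text{if } t\notin[1.1,1.9]\ \text{ or }\ u\ge\varepsilon^{-2}. \tag{10}$$
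Here $f$ will be a smooth function satisfying
$$f=K\ \text{ for }t\le1.2,\qquad f=0\ \text{ for }t\ge1.8,\qquad -\delta\le f\le K+1,\qquad|f'|\le C. \tag{11}$$
It suffices to work on $1\le t\le2$. There
$$v^\flat_u=\frac{\lambda(m^\flat)^2}{2t+3\lambda(m^\flat)^2}\le\frac13 .$$

**Step 1: the profile near $u=0$.** Take the profile of Lemma 7 for $K$ and $\delta/2$. Let $\chi(t)$ be a cut-off equal to $1$ on $[1.4,1.6]$ and supported in $(1.3,1.7)$. Outside $[1.4,1.6]$, replace the constants $A_0,B_0$ in (9) by
$$A=2t+\chi^2(A_0-2t),\qquad B=\lambda+\chi^2(B_0-\lambda).$$
Then $A\ge c$ and $(AB'/3-A'B)^2\le CB$. By Lemma 5 we get a profile $(v^0,m^0)$ on $0<u<3u_0$, where $u_0<\delta/8$ is independent of $\varepsilon$.

For $t\notin[1.3,1.7]$ it equals $(v^\flat+\text{const},\,m^\flat)$. On $u_0\le u\le2u_0$ the functions $v^0,m^0$ depend smoothly on $\lambda$, up to and including $\lambda=0$. So they are uniformly bounded in $C^2$ there, and $1-v^0_u\ge c$.

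**Step 2: extending $v$.** Choose:

* a non-increasing cut-off $\zeta(u)$, equal to $1$ for $u\le u_0$ and to $0$ for $u\ge2u_0$;
* a cut-off $\chi_1(t)$, equal to $1$ on $[1.3,1.7]$ and supported in $(1.2,1.8)$;
* a smooth $\psi(u)$ with $0\le\psi\le\frac\delta8(1+u)^{-3/2}$, equal to this upper bound for $u\le\varepsilon^{-2}/2$ and to $0$ for $u\ge\varepsilon^{-2}$.

Put $v=v^0$ for $u\le u_0$, and extend it by
$$v_u=\zeta\,v^0_u+(1-\zeta)(v^\flat_u+\chi_1^2\psi).$$
Then $0<v_u<1$. For $u\ge\varepsilon^{-2}$ we have $v=v^\flat-f(t)$, where
$$f=-g-\int_0^\infty(v_u-v^\flat_u)\,du .$$
The function $f$ is smooth because $v$ is smooth for $u>0$. The integral is at most $2u_0+\delta/4\le\delta/2$ in absolute value, and it vanishes for $t\notin(1.2,1.8)$. This gives (11), apart from the bound on $f'$.

Put $D=2\sqrt{v_u(1-v_u)}$. The last condition in (5) is $|v_t|<mD$. We claim that there is $u_1$, independent of $\varepsilon$, such that for small $\varepsilon$
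$$|v_t|\le CD\ \ \text{ for }u_0\le u\le u_1,\qquad\quad|v_t|<m^\flat D\ \ \text{ for }u\ge u_1. \tag{12}$$

*The range $u_0\le u\le2u_0$.* Write $Z=v^\flat_u+\chi_1^2\psi$. Inside $[1.3,1.7]$ we have $\chi_1=1$, and outside it we have $v^0_u=v^\flat_u$. In both cases
$$|\partial_t(Z-v^0_u)|\le C\chi_1,\qquad Z\ge c\,(v^0_u+\chi_1^2).$$
Now $v-v^0=\int_{u_0}^u(1-\zeta)(Z-v^0_u)\,du$, and $\zeta$ is monotone. Also $|v^0_t|\le C\sqrt{v^0_u}$ by (5). Hence
$$|v_t|\le C\Big(\sqrt{v^0_u}+\chi_1(1-\zeta)\Big),\qquad v_u\ge c\big(v^0_u+\chi_1^2(1-\zeta)\big).$$
Since $1-v_u\ge c$, this gives $|v_t|\le CD$.

*The range $u\ge2u_0$.* The same two cases, together with the bound on $\int\psi$, give $|\partial_t(v-v^\flat)|\le C\chi_1$. In particular $|f'|\le C$. Here $v^\flat_u\le v_u\le\frac12$, and the ratio (8) is less than $\frac12$. Therefore
$$|v_t|\le\frac{m^\flat D}{\sqrt2}+C\chi_1,\qquad D\ge\chi_1\sqrt{v^\flat_u+\psi}. \tag{13}$$
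On any fixed bounded range of $u$, this gives $|v_t|\le CD$.

For $1\le u\le\varepsilon^{-2}/2$ we have $m^\flat\ge u/5$, so $m^\flat\sqrt\psi\ge c\,u^{1/4}$. For $u\ge\varepsilon^{-2}/2$ we have $m^\flat\ge\varepsilon^{-2}/10$ and $v^\flat_u\ge c\,\varepsilon^2$, so $m^\flat\sqrt{v^\flat_u}\ge c/\varepsilon$. Thus $m^\flat\sqrt{v^\flat_u+\psi}$ exceeds any given constant on $u\ge u_1$, if $u_1$ is large and $\varepsilon$ is small. With (13), this proves (12).

**Step 3: extending $m$.** Take a constant $C_*$, independent of $\varepsilon$, that exceeds the constant in (12) and exceeds $m^0$ on $u\le u_0$. Let $m^*$ be a regularised maximum of $m^\flat$ and $C_*+u/(1+u)$. Then $m^*_u>0$ and $m^*\ge\max(C_*,m^\flat)$. For small $\varepsilon$, we also have $m^*=m^\flat$ on $u\ge\varepsilon^{-2}$.

Let $\zeta_1(u)$ be a non-decreasing cut-off, equal to $0$ for $u\le u_0/2$ and to $1$ for $u\ge u_0$. Let $\chi_2(t)$ be a cut-off equal to $1$ on $[1.2,1.8]$ and supported in $(1.1,1.9)$. Put
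$$m=\chi_2\big((1-\zeta_1)m^0+\zeta_1m^*\big)+(1-\chi_2)\,m^\flat .$$
Then $m_u>0$, because $m^*\ge m^0$ on $u\le u_0$. The inequality $|v_t|<mD$ holds everywhere:

* for $t\in[1.2,1.8]$ and $u\le u_0$, because $v=v^0$ and $m\ge m^0$;
* for $t\in[1.2,1.8]$ and $u\ge u_0$, by (12);
* for other $t$, because $v=v^\flat+\text{const}$ and $m\ge m^\flat$.

So $(v,m)$ is a profile satisfying (10), and it equals $(v^0,m^0)$ near $u=0$.

**Step 4: rescaling and cutting off.** Multiply $(u,v,m)$ by $\varepsilon^3$. By (7), this turns the flat profile for $\lambda=\varepsilon^6$ into the flat profile for $\lambda=1$. The region not covered by (10) becomes $\{1.1\le t\le1.9,\ u<\varepsilon\}$. In $\mathbb R^7$ it lies in $\{|p|\le\varepsilon/2,\ |x|\le2\}$.

By Lemmas 4 and 8 we have a closed positive form on $\mathbb R^7\#Q$. By (4), outside the region just described it equals
$$\varphi_1-\varepsilon^3\,df\wedge(\sigma+d\theta),\qquad f=f\big(\tfrac12(|x|^2-|p|^2)\big).$$
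Define $\varphi^\sharp$ by replacing this form, on $|p|\ge\varepsilon$, with
$$\varphi_1-\varepsilon^3\,d\Big(\varrho(|p|/\varepsilon)\,\big(f\sigma-df\wedge\theta\big)\Big).$$
Properties 1 and 2 hold by construction.

The term $-\varepsilon^3f\,d\big(\varrho(|p|/\varepsilon)\big)\wedge\sigma$ equals $f\,\nu(p/\varepsilon)\,\mu$. All other terms of $\varphi^\sharp-\varphi_1$ contain $df$, so they are supported where $1\le|x|\le3$. There $|df|,|\theta|\le C$, $|d\theta|\le C/\varepsilon$ and $|\sigma|\le\varepsilon^{-2}$. These terms are therefore $O(\varepsilon)$, and property 3 holds with $F=f$. ∎

If $\delta\max\nu\le\frac12$ and $\varepsilon$ is small, then $\varphi^\sharp$ is positive everywhere, by (L1).

## 6. Repairing a negative coefficient

**Proposition 10.** *For every $K>0$ there is $\delta_K>0$ with the following property. Let $O\subset\mathbb R^7$ be open, $\Phi$ a closed 3-form on $O$, and $G\in C_c^\infty(O)$, with*
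$$0\le G\le K,\qquad|\Phi+G\mu-\varphi_1|<\delta_K .$$
*Then for some $k$ there is a closed positive form on $O\#kQ$ which, outside the summing balls, equals $\Phi+d\beta$, with $\beta$ vanishing outside a compact subset of $O$.*

*Proof.* **A periodic model.** Cover $\mathbb R^4/7\mathbb Z^4$ by finitely many open unit balls with centres $x_j$, and take a subordinate partition of unity $g_j$. For $\ell$ large, choose points $p^{(j)}\in\mathbb R^3/\ell\mathbb Z^3$ whose balls of radius $3$ are embedded and disjoint. Put $\nu_j=\nu(p-p^{(j)})\,\mu$.

The complement of the closed unit balls about the $p^{(j)}$ is connected. The form $\nu_j-\nu_1$ has compact support in it and has integral zero. So $\nu_j-\nu_1=d\beta_j$, with $\beta_j$ vanishing near all these balls. On the product torus, the form
$$\nu_1+d\Big(\sum g_j\beta_j\Big)=\sum g_j\nu_j+\sum dg_j\wedge\beta_j$$
is closed and cohomologous to $\kappa\mu$, where $\kappa=4\pi/\ell^3$.

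Pull this form back by $(p,x)\mapsto(p/\varepsilon,x)$ and multiply it by $\varepsilon^3/\kappa$. We obtain a closed form on $(\mathbb R^3/\varepsilon\ell\mathbb Z^3)\times(\mathbb R^4/7\mathbb Z^4)$, cohomologous to $\mu$:
$$\Psi=\kappa^{-1}\sum_jg_j\,\nu(p/\varepsilon-p^{(j)})\,\mu+O(\varepsilon).$$

Call the translates of $T_\varepsilon$ and $T_{2\varepsilon}$ centred at the points $(\varepsilon p^{(j)},x_j)$ the *inner* and *outer tubes*. The outer tubes are disjoint, and $\Psi$ vanishes near the inner tubes.

In every outer tube insert the plug of Proposition 9, with $K/\kappa$ in place of $K$ and with $\delta\max\nu\le\frac12$. Call the resulting form $\varphi^{\rm per}$; it equals $\varphi_1$ outside the outer tubes. For $0\le s\le K$, outside the inner tubes,
$$\varphi^{\rm per}-s\Psi=\varphi_1+\sum_j\big(F_j-sg_j/\kappa\big)\,\nu(p/\varepsilon-p^{(j)})\,\mu+O(\varepsilon).$$
Here $F_j$ is the function of the $j$-th plug, extended by zero. We have $F_j\ge-\delta$ everywhere, and $F_j=K/\kappa$ at the points of the $j$-th outer tube where $g_j\ne0$. So at each point the right side is $\varphi_\lambda+O(\varepsilon)$ with $\frac12\le\lambda\le C$, where $C$ is independent of $\varepsilon$.

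Fix $\varepsilon$ small. By (L1) there is $\delta'>0$ such that:

$(*)$ *Any 3-form within $\delta'$ of $\varphi_1$, or within $\delta'$ of a value of $\varphi^{\rm per}-s\Psi$ outside the inner tubes with $0\le s\le K$, is positive.*

Lift everything to $\mathbb R^7$, and fix a periodic 2-form $\beta_0$ with $d\beta_0=\mu-\Psi$. All these choices depend only on $K$, as will the constants below.

**Inserting the model.** Pull back $O$, $\Phi$ and $G$ by the dilation $z\mapsto Rz$, and multiply $\Phi$ by $R^{-3}$. This preserves the hypotheses. By taking $R$ small, we may assume that $|dG\wedge\beta_0|<\delta_K$, and that every outer tube meeting $\operatorname{supp}G$ lies in $O$. Call these finitely many tubes *active*. The closed form
$$\Phi_1=\Phi+d(G\beta_0)=\Phi+G\mu-G\Psi+dG\wedge\beta_0$$
is within $2\delta_K$ of $\varphi_1-G\Psi$.

Each active inner tube has a convex neighbourhood of fixed size, inside its outer tube, on which $\Psi=0$. There $\Phi_1-\varphi_1$ is closed and of size at most $2\delta_K$. The Poincaré lemma gives a primitive of size at most $C\delta_K$. Cut these primitives off and subtract their derivatives from $\Phi_1$. We obtain a closed form $\Phi_2$ that equals $\varphi_1$ near each active inner tube, and
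$$|\Phi_2-(\varphi_1-G\Psi)|\le C\delta_K .$$

Replace each active inner tube by $(T_\varepsilon\#Q,\varphi^\sharp)$. On the rest of each active outer tube use $\Phi_2+\varphi^\sharp-\varphi_1$, and elsewhere use $\Phi_2$. The result is smooth and closed, and it is positive on the replaced tubes.

On the rest of the active tubes, and at all other points of $\operatorname{supp}G$, it is within $C\delta_K$ of $\varphi^{\rm per}-G\Psi$. At the remaining points it is within $C\delta_K$ of $\varphi_1$. By $(*)$ it is positive, provided $C\delta_K<\delta'$. The statement about $\beta$ follows from property 2 of Proposition 9. ∎

## 7. Proof of Theorem 2

We use Gromov's convex integration theorem ([Gr, §2.4]; [EM, Theorem 18.4.1]). A first-order differential relation is *ample* if, in each principal affine subspace of a fibre of the 1-jet bundle, every path component of the relation has that whole subspace as its convex hull. The theorem says: *if an open ample relation has a formal solution that is holonomic near a closed set, then it has a genuine solution agreeing with the formal one near that set.*

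**Step 1: a closed form that is definite on level sets.** Choose a function $t$ on $M$ with finitely many critical points. At each critical point outside $S$, take coordinates in which $\varphi$ equals $\varphi_1$ at that point. Modify $\varphi$ slightly, and $\Phi$ by an exact form, within a small ball, so that both equal $\varphi_1$ near the point. We may then add these points to $S$.

Away from $\partial M$ and the critical points, consider the following open relation on 2-forms $\beta$:
$$(\Phi+d\beta)|_{\ker dt}\ \text{ is definite.}$$
By (L2), prescribing the value $0$ and the formal derivative $\varphi-\Phi$ gives a formal solution. It is holonomic near $S$.

The relation is ample, by the same mechanism as in the known h-principle for closed definite forms in dimension six (see [D1, §4] and [Ma]). Here is the verification. Along a principal subspace, a definite form $\rho$ on $W=\ker dt$ changes to $\rho+\xi\wedge\beta'$, with $\xi\in W^*$ fixed and $\beta'$ arbitrary. If $\xi=0$ there is nothing to prove. Otherwise choose coordinates $z_l=x_l+iy_l$ with $\rho=\operatorname{Re}(dz_1dz_2dz_3)$ and $\xi=dx_1$. The forms in question are
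$$dx_1\wedge(\Omega+dy_1\wedge\alpha)-dy_1\wedge\operatorname{Im}(dz_2dz_3),$$
where $\Omega$ is any 2-form and $\alpha$ any 1-form on $\mathbb C^2$.

A shear removes $\alpha$. The form is then definite whenever $\Omega$ and $\operatorname{Im}(dz_2dz_3)$ span a positive definite plane for the wedge product. This says that the component of $\Omega$ in $\operatorname{Im}(dz_2dz_3)^\perp\cong\mathbb R^{2,3}$ has positive square. The set of such vectors is connected, contains $\operatorname{Re}(dz_2dz_3)$, and has convex hull $\mathbb R^{2,3}$. This proves ampleness.

After replacing $\Phi$ by $\Phi+d\beta$, we may therefore assume that $\Phi|_{\ker dt}$ is definite on $M\setminus S$, and still $\Phi=\varphi$ near $S$.

**Step 2: decomposing the defect.** By (L2), $\varphi$ singles out a complex structure, hence an orientation, on $\ker dt$. Let $J$ be the complex structure of $\Phi|_{\ker dt}$ with that orientation. Let $\omega$ be a positive $(1,1)$-form for $J$, extended to a 2-form on $M\setminus S$.

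The form $\Phi$ is already positive near $S$. So by (L2) and compactness, there is a function $\chi\ge0$, compactly supported in $M\setminus S$, such that
$$\varphi'=\Phi+\chi\,dt\wedge\omega$$
is positive on $M$. Using the metric of $\varphi'$, put
$$K=1+25\max|\chi\,dt\wedge\omega| ,$$
and take $\delta_K$ from Proposition 10.

Near any point of $\operatorname{supp}\chi$, a unitary coframe $\alpha_1,\alpha_2,\alpha_3$ for $\omega$ gives $\omega=\xi_1+\xi_2+\xi_3$ on $\ker dt$, where $\xi_l=\frac i2\alpha_l\wedge\bar\alpha_l$. Since $0\le\xi_l\le\omega$, we have $|dt\wedge\xi_l|\le|dt\wedge\omega|$. Put $\mu_l=dt\wedge\xi_l/|dt\wedge\xi_l|$.

By (L3), each pair $(\varphi',\mu_l)$ is pointwise linearly equivalent to $(\varphi_1,\mu)$. In other words, $\mu_l$ is the volume form of $E$ in a splitting $E\oplus V$ as in [AS]. Hence every point of $\operatorname{supp}\chi$ has a neighbourhood in $M\setminus S$ that carries, for each $l$, coordinates in which
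$$|\varphi'-\varphi_1|<\delta_K/3,\qquad|\mu_l-\mu|<\delta_K/(3K). \tag{14}$$

Since $M$ has covering dimension $7$, we can cover $\operatorname{supp}\chi$ by finitely many open sets $O_j$, each inside such a neighbourhood, with colours $r(j)\in\{1,\dots,8\}$ such that sets of equal colour are disjoint. Write $\xi_{jl}$ and $\mu_{jl}$ for the forms on $O_j$. Choose $\chi_j\in C_c^\infty(O_j)$ with $0\le\chi_j\le1$ and $\sum\chi_j=1$ on $\operatorname{supp}\chi$.

**Step 3: separating the pieces.** Choose 24 smooth 1-periodic functions $h_{rl}$, for $1\le r\le8$ and $1\le l\le3$, with disjoint supports, mean $1$, and $0\le h_{rl}\le25$. Let $H_{rl}$ be a periodic primitive of $1-h_{rl}$. For large $L$ put
$$\Phi_L=\Phi+d\Big(L^{-1}\sum_{j,l}H_{r(j)l}(Lt)\,\chi_j\,\chi\,\xi_{jl}\Big).$$
Then
$$\Phi_L=\varphi'-\sum_{j,l}G_{jl}\,\mu_{jl}+O(1/L),\qquad G_{jl}=h_{r(j)l}(Lt)\,\chi_j\,\chi\,|dt\wedge\xi_{jl}| .$$
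The functions $G_{jl}$ satisfy $0\le G_{jl}\le K$ and have pairwise disjoint compact supports. For large $L$, the form $\Phi_L$ is positive outside these supports.

Choose pairwise disjoint open neighbourhoods of the supports, each inside the corresponding $O_j$. On the neighbourhood of $\operatorname{supp}G_{jl}$, in the coordinates of (14), we have for large $L$
$$|\Phi_L+G_{jl}\,\mu-\varphi_1|<\delta_K .$$
Apply Proposition 10 in each of these neighbourhoods. This gives the required closed G₂-structure on $M\#k_0Q$ for some $k_0$.

**Step 4: larger $k$.** By the Poincaré lemma, any closed G₂-structure can be made equal to $\varphi_1$ on a small coordinate ball by adding a $C^0$-small exact form supported nearby. Do this away from $S$ and the earlier summands. In that ball insert a rescaled plug that is positive everywhere, as at the end of §5. This increases $k$ by one. ∎

## 8. Proof of Corollary 3

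**Parts 1 and 2.** Let $\Gamma$ be a finitely presented group. Embed a finite 2-complex with fundamental group $\Gamma$ in $\mathbb R^8$, and let $M_\Gamma$ be the boundary of a smooth regular neighbourhood. This is a closed spin 7-manifold with fundamental group $\Gamma$. For part 1 take $M_\Gamma=S^7$.

By Theorem 1, for large $k$ the manifold
$$X_k=M_\Gamma\#(S^2\times S^5)\#kQ$$
has a closed G₂-structure. Its fundamental group is $\Gamma$, and $b_3(X_k)$ grows with $k$.

Suppose that $X_k$ had a torsion-free G₂-structure $\varphi$. Wedging with the parallel form $\varphi$ preserves harmonic forms, and it is pointwise injective on 2-forms (see [J]). So cup product with $[\varphi]$ would be injective on $H^2(X_k;\mathbb R)$. But the nonzero degree-2 class coming from $S^2\times S^5$ has zero product with all of $H^3(X_k;\mathbb R)$. This is a contradiction.

**Part 3.** Apply Theorem 1 to the connected sum of $b_1$ copies of $S^1\times S^6$ and $b_2$ copies of $S^2\times S^5$, once with and once without an extra summand $S^3\times S^4$.

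**Part 4.** Let $\rho$ be an exact definite form on a closed oriented 6-manifold $Y$, and let $\omega$ tame its complex structure. By (L2), $\rho+d(t\omega)$ is an exact G₂-structure on a thin collar of $Y$.

Since $\Omega_6^{\rm Spin}=0$, the manifold $Y$ with its induced spin structure bounds a compact connected spin manifold $M$. A G₂-structure is determined by a metric and a unit section of the rank 8 spinor bundle. As $8>7$, the G₂-structure near $Y$ extends to a G₂-structure $\varphi$ on $M$. Being exact, it also extends to a closed form $\Phi$ on $M$. Apply Theorem 2 with $S=\partial M$. ∎
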